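\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}

\title{A nested interface method for the height fluctuations of periodic dimer models on arbitrary simply connected regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The height function of a random domino or lozenge tiling is expected to fluctuate logarithmically, whatever the shape of the region. This has been established for special families of regions, while the general bound on the variance is linear in the distance from the boundary. We prove the logarithmic bound for every periodic bipartite planar dimer model and every simply connected region. If the region has $n$ faces, each height difference $X$ satisfies
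$$
\E\exp\big(\lambda(X-\E X)\big)\le \exp\big(\tfrac12 C\lambda^2\log n\big),\qquad \lambda\in\mathbb R,
$$
where $C$ depends only on the periodic graph. In particular $\Var X\le C\log n$, and with high probability the whole surface lies within $\mathcal O(\log n)$ of its mean.

The proof splits the difference between the surface and a translated copy into updates attached to nested interfaces, plus a bounded remainder. It also shows that the spectrum associated with a cut of the region decays at the rate known for Sylvester equations with low-rank right-hand side.
\end{abstract}

\section{Introduction}

We study random perfect matchings of finite pieces of a periodic planar graph. Let $\G$ be a connected bipartite graph drawn in the plane, with bounded faces. We assume that $\Z^2$ acts on $\G$ by colour-preserving translations with finitely many orbits, that $\G$ has a periodic perfect matching $M_*$, and that the edges carry positive periodic weights $w(e)$.

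A \emph{region} is a finite subgraph $G\subset\G$ that has a perfect matching and whose bounded faces are all faces of $\G$. The second condition expresses simple connectivity. We denote by $D$ the set of bounded faces of $G$ and assume $n:=|D|\ge2$. The \emph{dimer model} on $G$ picks a perfect matching $M$ with probability proportional to $w(M):=\prod_{e\in M}w(e)$. The square and hexagonal lattices with unit weights give the uniform domino and lozenge tilings of any tileable simply connected domain.

Orient each edge from black to white. For a function $f$ on the faces, let $\nabla f(e)$ be its value on the left of $e$ minus its value on the right. Fix a perfect matching $M_0$ of $G$. The \emph{height function} of $M$ \cite{thurston} is the unique integer function $h$ on the faces of $\G$ such that
\begin{equation}\label{eq:height}
\nabla h=\one_M-\one_{M_0},\qquad h=0\ \text{ outside } D.
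\end{equation}
The fluctuation $h-\E h$ does not depend on $M_0$.

The Gaussian free field picture of Kenyon and Okounkov \cite{ko,gorin} predicts that $\Var h(x)$ is at most of order $\log n$. The problem addressed here is to prove this bound with no assumption on the boundary. The boundary may be rough at every scale, and may force frozen, liquid and gaseous zones to meet in any pattern.

\subsection{Related work}

For general regions, Cohn, Elkies and Propp \cite{cep} showed by a martingale argument that $h(x)$ is sub-Gaussian, with variance proxy proportional to the distance from $x$ to the boundary. In a region of diameter $L$ this gives fluctuations $\mathcal O(\sqrt L)$. Their estimate underlies the variational principle \cite{ckp} and is an ingredient in the proof of universality of local statistics \cite{aggarwal}. We know of no earlier bound of smaller polynomial order that holds uniformly over all regions.

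Much more is known when exact formulas or a good discrete complex analysis are available. Logarithmic variance holds for the translation-invariant liquid measures \cite{kenyon97,kos} and in the Aztec diamond \cite{johansson}. Gaussian limits are known for Temperleyan regions \cite{kenyon00}, for certain regions without frozen zones \cite{kenyon08,blr}, and for trapezoids \cite{petrov,bg}. They also follow from regularity assumptions on an auxiliary embedding \cite{clr}. Concentration at scales far below $\sqrt L$ has been proved for nearly planar boundary data \cite{cmst} and, at scale $L^\delta$ around the limit shape, for strips and polygons under regularity conditions \cite{huang,ah}. These results are more precise than ours where they apply, but each one restricts the boundary.

Our strategy has a parallel in numerical linear algebra. Massei and Robol \cite{mr} solve Laplace-like tensor equations by writing the solution as a base term plus updates attached to a nested family of cuts. An update has only $\mathcal O(\log\kappa\,\log(1/\varepsilon))$ relevant modes, where $\kappa$ is the condition number, because its residual is a product of rational factors of modulus at most one; see also \cite{bt}. They further show that inexact steps perturb this residual only additively.

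The variance of a dimer height measures the number of relevant modes of a cut (Section~\ref{sec:decay}). The logarithmic bound therefore asks for the same low-rank property. The estimates of \cite{mr} do not apply, since the Kasteleyn operator of a region is neither separable nor positive definite. The resemblance to that work lies in the scheme: nested updates, a product bound for the residual, and additive control of many inexact steps.

The tools used to carry it out have their own history. Switching the loops of two superposed matchings is standard in the double-dimer model \cite{kenyon14}, and is a case of cluster swapping \cite{sheffield}. Comparing a planar Gibbs measure with its own translate is a classical route to qualitative translation invariance \cite{aizenman,cpst}. The passage from a zero-free half-plane to a sum of independent variables is used in \cite{lprs}, and finer information on the zeros for graphs on an annulus can be found in \cite{dks}. Our last step is an elementary fact on chords of planar curves, in the spirit of \cite{hopf}.

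\subsection{Main contributions}

Our main result is that, for all faces $p,q$ of every region,
\begin{equation}\label{eq:main}
\Var\big(h(p)-h(q)\big)\le C\log n .
\end{equation}
The constant depends only on $\G$ and its period lattice, and not on the weights. More precisely, we obtain the following.
\begin{itemize}
\item The bound \eqref{eq:main} persists when the measure is tilted by $\exp(\lambda(h(p)-h(q)))$, uniformly in $\lambda\in\mathbb R$ (Theorem~\ref{thm:main}).
\item Height differences have Gaussian tails at scale $\sqrt{\log n}$ over the full range of deviations. With high probability $\max_x|h(x)-\E h(x)|=\mathcal O(\log n)$ (Corollary~\ref{cor:tails}).
\item On a straight cut of the hexagonal lattice, all but $\mathcal O(\log n\,\log(1/\varepsilon))$ eigenvalues of the correlation kernel lie within $\varepsilon$ of $0$ or $1$ (Corollary~\ref{cor:decay}).
\end{itemize}
Section~\ref{sec:scheme} outlines the argument and introduces the splitting. Section~\ref{sec:same} treats two copies of the model on the same region, and Section~\ref{sec:shift} two copies on translated regions. Section~\ref{sec:bounds} contains the main theorem and its consequences. The proof of the theorem uses no external result beyond elementary plane topology.

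\subsection{Notation}

Faces of $\G$ are denoted by $x,y,p,q,\dots$, and $x+a$ is the translate of $x$ by $a\in\Z^2$. We write $\U$ for the set of the four unit vectors of $\Z^2$, and $\dist$ for the distance in the dual graph. The distance from $x$ to the faces outside $D$ is $\depth(x)$, so that $|h(x)|\le\depth(x)$. The symbol $\infty$ stands for a fixed face outside $D$ and outside all the sets $D+a$, $a\in\U$. For a cycle $\gamma$, we let $\one_\gamma$ be the indicator of the faces that it encloses. Every vertex and edge enclosed by a cycle of $G$ belongs to $G$, and every enclosed face belongs to $D$.

We fix an integer $\ell\ge1$, depending only on the periodic graph, with two properties.
\begin{itemize}
\item[(L1)] $\dist(x,x+a)\le\ell$ for all faces $x$ and all $a\in\U$.
\item[(L2)] For every dual path $z_0,\dots,z_k$ there are faces $x_0=z_0,x_1,\dots,x_T$ with $T\le\ell k$, such that each $x_{i+1}$ is a translate of $x_i$ by a unit vector, each $x_i$ is within distance $\ell$ of the path, and $\dist(x_T,z_k)\le\ell$.
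\end{itemize}
To obtain (L2), replace each $z_j$ by a nearest translate of $z_0$. Consecutive replacements differ by a vector from a fixed finite set, and we interpolate between them by unit steps.

\section{High-level description of the nested interface scheme}\label{sec:scheme}

Fix two faces $p,q$ and $\lambda\in\mathbb R$. Until the end of Section~\ref{sec:variance}, all probabilities refer to the tilted measure
\begin{equation}\label{eq:tilt}
\mu(M)\ \propto\ w(M)\exp\big(\lambda(h(p)-h(q))\big).
\end{equation}
We set
$$
d(x,y):=\Var\big(h(x)-h(y)\big).
$$
The proof that $d(p,q)=\mathcal O(\log n)$ has four steps.
\begin{enumerate}
\item Superpose two independent samples, the second one possibly translated by one period. The difference of their heights is a sum of updates with independent signs, one for each free loop, plus a bounded remainder.
\item With high probability, the number of free loops that separate $x$ from $y$ is comparable to $d(x,y)$, up to an additive term $\mathcal O(\log n)$.
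\item If many loops screen the pair $x,y$ from $p$, $q$ and the boundary, then translating the pair by one period changes $d(x,y)$ by a polynomially small amount.
\item If $d(p,q)\gg\log n$, there is a long nest of loops. In the middle of it, a pair separated by many loops can be translated until both faces touch the same loop. This contradicts steps 2 and 3.
\end{enumerate}

\subsection{Loops and the splitting of the height}

Let $a\in\U\cup\{0\}$. Let $M,\widetilde M$ be independent samples of $\mu$, with height functions $h,\widetilde h$, and put
$$
G':=G+a,\qquad D':=D+a,\qquad M':=\widetilde M+a,\qquad h'(x):=\widetilde h(x-a).
$$
By periodicity of the weights, the probability of the pair $(M,M')$ is proportional to
\begin{equation}\label{eq:pair}
w(M)\,w(M')\exp\big(\lambda(h(p)-h(q)+h'(p+a)-h'(q+a))\big).
\end{equation}

The symmetric difference $M\triangle M'$ has maximum degree two, so its components are vertex-disjoint paths and cycles. A component is a \emph{loop} if it is a cycle contained in $G\cap G'$, and is \emph{stray} otherwise. A loop is \emph{free} if it separates neither $p$ from $p+a$ nor $q$ from $q+a$.

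A step in the dual graph crosses at most one loop. Hence, by (L1), at most $2\ell$ loops are not free. We write $N_a(x,y)$ for the number of free loops that separate $x$ from $y$. It satisfies the triangle inequality, and $N_a(x,y)\le\dist(x,y)$.

A loop $\gamma$ alternates between $M$ and $M'$. There is therefore a sign $s_\gamma$ such that $\nabla(s_\gamma\one_\gamma)=\one_M-\one_{M'}$ on the edges of $\gamma$. We define the \emph{remainder} $\psi$ by the splitting
\begin{equation}\label{eq:split}
h-h'=\psi+\sum_{\gamma\text{ free}}s_\gamma\one_\gamma .
\end{equation}
To \emph{switch} $\gamma$ is to replace $(M,M')$ with $(M\triangle\gamma,M'\triangle\gamma)$.

\begin{lemma}\label{lem:switch}
Switching a free loop $\gamma$ preserves the probability of the pair, the set of free loops, the sum $h+h'$ and the remainder $\psi$. It reverses $s_\gamma$ and no other sign. Consequently, given the class of $(M,M')$ under such switches, $\psi$ is determined and the signs of the free loops are independent and uniform.
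\end{lemma}
\begin{proof}
Since $\gamma\subset G\cap G'$, the switch produces perfect matchings of $G$ and $G'$. It leaves $M\triangle M'$ and $w(M)w(M')$ unchanged. It replaces $h$ with $h-s_\gamma\one_\gamma$, $h'$ with $h'+s_\gamma\one_\gamma$, and $s_\gamma$ with $-s_\gamma$. Thus $h+h'$ and $\psi$ do not change. The exponent in \eqref{eq:pair} does not change either, because $\one_\gamma(p)=\one_\gamma(p+a)$ and $\one_\gamma(q)=\one_\gamma(q+a)$.
\end{proof}

\section{Two copies on the same region}\label{sec:same}

We start with $a=0$, where the splitting has no remainder. Every component of $M\triangle M'$ is a free loop, and \eqref{eq:height} gives $\psi=0$. Taking second moments in \eqref{eq:split}, we find
\begin{equation}\label{eq:metric}
d(x,y)=\tfrac12\,\E N_0(x,y).
\end{equation}
In particular $d$ satisfies the triangle inequality, and $d(x,y)\le\frac12\dist(x,y)$.

The next lemma provides the product bound on which the analysis rests.

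\begin{lemma}\label{lem:product}
Let $X=h(x)-h(y)$. The Laurent polynomial $P(z):=\E z^X$ has no zeros with $\operatorname{Re}z>0$. Moreover, for $|\theta|\le\frac12$,
\begin{equation}\label{eq:product}
\big|\E\exp(\ii\theta X)\big|\le\exp\big(-\theta^2d(x,y)/5\big),\qquad
\E\exp\big(\theta(X-\E X)\big)\le\exp\big(\theta^2d(x,y)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $X'=h'(x)-h'(y)$ and $N=N_0(x,y)$. By Lemma~\ref{lem:switch}, given the switching class we have
$$
X=k+\sum_{j=1}^N\xi_j,\qquad X'=k+\sum_{j=1}^N(1-\xi_j),
$$
where the integer $k$ is determined and the $\xi_j$ are independent fair bits. Therefore
$$
|P(z)|^2=\E\big[z^X\bar z^{X'}\big]=\E\big[|z|^{2k}(\operatorname{Re}z)^N\big],
$$
which is positive when $\operatorname{Re}z>0$.

It follows that $P$ is a monomial times a product of linear and quadratic polynomials with nonnegative coefficients. We normalize each factor to have value $1$ at $z=1$. Then $X$ has the law of a constant plus a sum of independent variables $Y_j\in\{0,1,2\}$, and $\sum_j\Var Y_j=d(x,y)$.

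Let $Y_j'$ be an independent copy of $Y_j$. Since $1-\cos t\ge2t^2/\pi^2$ for $|t|\le\pi$,
$$
\big|\E\exp(\ii\theta Y_j)\big|^2=\E\cos\big(\theta(Y_j-Y_j')\big)\le1-\frac{4\theta^2}{\pi^2}\Var Y_j .
$$
Since $\exp(t)\le1+t+t^2$ for $|t|\le1$,
$$
\E\exp\big(\theta(Y_j-\E Y_j)\big)\le1+\theta^2\Var Y_j .
$$
Multiplying over $j$ and using $2/\pi^2>1/5$ gives \eqref{eq:product}.
\end{proof}

\section{Two copies on translated regions}\label{sec:shift}

When $a\ne0$ the two boundaries do not match, and stray components may enter the interior. We show that their total effect on the height is bounded, and that with high probability it cancels for a pair of faces screened by many loops.

\subsection{Analysis of the remainder}

We first remove the contribution of the reference matching. There is a function $H$ on $D$ such that $\nabla H=\one_{M_0}-\one_{M_*}$ on every edge between two faces of $D$. Indeed, a simple closed dual path in $D$ avoids the unbounded face of $G$, so it encloses only vertices of $G$. Both $M_0$ and $M_*$ cover each such vertex once, so the flux of their difference through the path is zero. We define the deterministic function
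$$
g(x):=H(x)-H(x-a),\qquad x\in D\cap D'.
$$
If $\depth(x)\ge\ell+1$, then by (L1) a dual path of length at most $\ell$ joins $x$ to $x-a$ inside $D$. In that case $x\in D\cap D'$ and $|g(x)|\le\ell$.

Let $\widehat\psi:=h-h'-\sum_\gamma s_\gamma\one_\gamma$, where the sum now runs over all loops, free or not. Since $M_*$ is periodic, $\nabla(h-h'+g)=\one_M-\one_{M'}$ on every edge between two faces of $D\cap D'$. Hence
\begin{equation}\label{eq:flat}
\nabla(\widehat\psi+g)(e)=0\quad\text{for each such edge $e$ that is not on a stray component.}
\end{equation}

\begin{lemma}\label{lem:remainder}
For every pair $(M,M')$ and every face $x$, we have $|\psi(x)|\le11\ell$.
\end{lemma}
\begin{proof}
We have $|h(x)|\le\depth(x)$ and $|h'(x)|\le\depth(x)+\ell$, and at most $\depth(x)$ loops enclose $x$. Call a face \emph{deep} if its depth is at least $\ell+2$. If $x$ is not deep, these bounds give $|\widehat\psi(x)|\le4\ell+3$.

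Suppose that $x$ is deep. Consider the dual paths from $x$ that cross no stray component and whose faces, except possibly the last, are deep. Let $R$ be the set of their endpoints. All faces of $R$ have depth at least $\ell+1$, and $\widehat\psi+g$ is constant on $R$ by \eqref{eq:flat}.

We claim that $R$ contains a face that is not deep. Otherwise every edge with exactly one side in $R$ lies on a stray component. These edges form a nonempty finite graph with even degrees, which contains a cycle. The cycle is a component of $M\triangle M'$, since that graph has maximum degree two. Its edges border faces of $D\cap D'$, so it lies in $G\cap G'$. It is then a loop, a contradiction.

Comparing $x$ with a face of $R$ that is not deep, and using $|g|\le\ell$ on $R$, we get $|\widehat\psi(x)|\le6\ell+3$. At most $2\ell$ loops are not free, so in all cases $|\psi(x)|\le8\ell+3\le11\ell$.
\end{proof}

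\subsection{Counting the interfaces}

From now on we use the parameters
\begin{equation}\label{eq:param}
B:=22\ell,\qquad \delta:=\big(4B\ell(n+1)\big)^{-2},\qquad \Lambda:=\big\lceil3B^2\log(23/\delta)\big\rceil .
\end{equation}
Note that $\Lambda\ge\ell+1$, and that $\Lambda=\mathcal O(\log n)$ with a constant depending only on $\ell$.

\begin{lemma}\label{lem:count}
For all $a\in\U\cup\{0\}$ and all faces $x,y$, with probability at least $1-\delta$,
\begin{equation}\label{eq:count}
\tfrac15d(x,y)-\Lambda\ \le\ N_a(x,y)\ \le\ 6d(x,y)+\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Write $d=d(x,y)$, $N=N_a(x,y)$ and $\theta=1/B$. Set
$$
X=h(x)-h(y),\qquad X'=h'(x)-h'(y),\qquad b=\psi(x)-\psi(y).
$$
The variables $X$ and $X'$ are independent, and $|\theta b|\le1$ by Lemma~\ref{lem:remainder}. By Lemma~\ref{lem:switch}, given the switching class, $X-X'$ is $b$ plus a sum of $N$ independent uniform signs. Thus $\E(X-X')=\E b$, and
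\begin{align}
\E\exp\big(\ii\theta(X-X')\big)&=\E\big[\exp(\ii\theta b)\cos^N\theta\big],\label{eq:cos}\\
\E\exp\big(\theta(X-X')\big)&=\E\big[\exp(\theta b)\cosh^N\theta\big].\label{eq:cosh}
\end{align}

Take real parts in \eqref{eq:cos}. Since $\cos(\theta b)\ge\frac12$ and $\cos\theta\ge\exp(-\theta^2)$, Lemma~\ref{lem:product} gives
$$
\E\exp(-\theta^2N)\le2\,\big|\E\exp(\ii\theta X)\big|\le2\exp(-\theta^2d/5).
$$
By Markov's inequality, $\Prob(N<d/5-\Lambda)\le2\exp(-\theta^2\Lambda)$.

For the other tail, $X'$ has the law of $h(x-a)-h(y-a)$, so $\Var X'\le d+\ell$ by \eqref{eq:metric} and (L1). Apply Lemma~\ref{lem:product} to $X$ and $X'$ in \eqref{eq:cosh}, and use $\cosh\theta\ge\exp(\theta^2/3)$. This gives
$$
\E\exp(\theta^2N/3)\le\exp\big(2+\theta^2(2d+\ell)\big)\le\exp(3+2\theta^2d).
$$
Hence $\Prob(N>6d+\Lambda)\le\exp(3-\theta^2\Lambda/3)$. The two tails add up to at most $23\exp(-\theta^2\Lambda/3)\le\delta$.
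\end{proof}

\subsection{The error of one inexact translation}

In a finite region, translation is not a symmetry of the model. The following lemma bounds the error made by treating it as one.

\begin{lemma}\label{lem:step}
Let $a\in\U$, and let $x,y$ be faces such that
\begin{equation}\label{eq:screen}
d(x,t)>30\,d(x,y)+10\Lambda\qquad\text{for }t=p,q,\infty .
\end{equation}
Then
$$
\Big|\sqrt{d(x,y)}-\sqrt{d(x-a,y-a)}\Big|\le\frac1{\ell(n+1)} .
$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count} and \eqref{eq:screen}, with probability at least $1-4\delta$ we have $N_a(x,t)>N_a(x,y)$ for all three choices of $t$. On this event, for each $t$ there is a free loop $\gamma_t$ with $t$ on one side and both $x$ and $y$ on the other. We show that then
\begin{equation}\label{eq:const}
\psi(x)-\psi(y)=g(y)-g(x).
\end{equation}

The loop $\gamma_\infty$ encloses $x$ and $y$. Every face inside it belongs to $D\cap D'$, and every vertex and edge inside it belongs to $G\cap G'$. A component of $M\triangle M'$ lying inside $\gamma_\infty$ therefore has no endpoint, and is a loop. By \eqref{eq:flat}, the function $\widehat\psi+g$ is constant inside $\gamma_\infty$. So \eqref{eq:const} holds with $\widehat\psi$ in place of $\psi$.

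It remains to check that a loop $\beta$ that is not free cannot separate $x$ from $y$. Suppose that $\beta$ separates $p$ from $p+a$; the case of $q$ is the same. These two faces lie on the same side of $\gamma_p$, because $\gamma_p$ is free. Since $\beta$ is disjoint from $\gamma_p$, it lies on that side too. The other side is connected, misses $\beta$, and contains $x$ and $y$. This proves \eqref{eq:const}.

Let $X,X',b$ be as in the proof of Lemma~\ref{lem:count}, and let $\Theta$ be the map that switches all the free loops. It is a measure-preserving involution by Lemma~\ref{lem:switch}, and \eqref{eq:split} gives $X\circ\Theta=X'+b$. The standard deviations of $X$ and $X'$ therefore differ by at most $\sqrt{\Var b}$. We have $|b|\le B$, and by \eqref{eq:const} the variable $b$ takes one fixed value with probability at least $1-4\delta$. Hence
$$
\sqrt{\Var b}\le4B\sqrt\delta=\frac1{\ell(n+1)} .\qedhere
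$$
\end{proof}

\section{Fluctuation bounds}\label{sec:bounds}

\subsection{The variance}\label{sec:variance}

By Lemma~\ref{lem:step}, a sequence of $\ell n$ translations accumulates an error of at most $1$. This is enough to move a pair of faces along any simple dual path in the region, as long as the pair remains screened.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $\G$ and its period lattice, with the following property. For all positive periodic weights, every region with $n\ge2$ bounded faces, all faces $p,q$ and every $\lambda\in\mathbb R$, the measure \eqref{eq:tilt} satisfies
$$
\Var\big(h(p)-h(q)\big)\le C\log n .
$$
\end{theorem}
\begin{proof}
Take $a=0$. All the faces outside $D$ are equivalent for both $d$ and $N_0$, and $(n+1)^2\delta<1$. By Lemma~\ref{lem:count} there is a pair $(M,M')$ for which \eqref{eq:count} holds for all faces at once. We fix such a pair and write $N=N_0$, so that
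\begin{equation}\label{eq:compare}
\tfrac16\big(N(x,y)-\Lambda\big)\le d(x,y)\le5\big(N(x,y)+\Lambda\big)\qquad\text{for all }x,y .
\end{equation}
The rest of the proof is deterministic. Put
$$
K:=400\Lambda,\qquad m:=4\cdot10^5\Lambda .
$$
We show that $N(p,q)<4m$. By \eqref{eq:compare} this gives $d(p,q)\le10^7\Lambda$, which proves the theorem.

\emph{A nest of loops.} Suppose that $N(p,q)\ge4m$. A loop that separates $p$ from $q$ encloses exactly one of them. By symmetry, we may assume that at least $2m$ loops enclose $p$ and not $q$. List the loops around $p$ from the inside out as $\gamma_1,\gamma_2,\dots$. The first $2m$ of them do not enclose $q$.

Remove all the loops from the plane, and let $R_j$ be the set of faces in the component that lies just inside $\gamma_j$. Each $R_j$ is connected in the dual graph, and $R_{j+1}$ lies just outside $\gamma_j$. For $z\in R_j$ with $j\le m$,
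\begin{equation}\label{eq:middle}
N(z,p)=j-1,\qquad N(z,q)\ge m,\qquad N(z,\infty)\ge m .
\end{equation}

\emph{A pair separated by many loops.} Choose $v\in R_{m-K}$. By (L2) there is $u\in\Z^2$ such that $v+u$ is within distance $\ell$ of a face of $R_{m-\ell}$. A dual path from $R_{m-\ell}$ to the outside of $\gamma_m$ crosses at least $\ell+1$ loops, so $\gamma_m$ encloses $v+u$. Moreover $K-2\ell\le N(v,v+u)\le K$. In particular $u\ne0$, and \eqref{eq:compare} gives
\begin{equation}\label{eq:start}
66\Lambda\le d(v,v+u)\le2005\Lambda .
\end{equation}

\emph{A chord with the same displacement.} Let $J$ be the closed disk bounded by $\gamma_m$. The face $v+u$ lies in both $J$ and $J+u$. If the Jordan curves $\gamma_m$ and $\gamma_m+u$ were disjoint, one of these disks would contain the other. This is impossible, since a nonempty compact set cannot contain a nonzero translate of itself. The two cycles therefore share a vertex. In other words, there is a vertex $\nu$ such that $\nu$ and $\nu+u$ both lie on $\gamma_m$.

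Let $v^*\in R_m$ be a face incident to $\nu$. No other loop passes through $\nu+u$, so the face $v^*+u$ belongs to $R_m\cup R_{m+1}$. Thus $N(v^*,v^*+u)\le1$.

\emph{Moving the pair onto the chord.} Join $v$ to $v^*$ by a simple dual path in $R_{m-K}\cup\dots\cup R_m$. Its faces lie in $D$, so its length is less than $n$. Let $x_0=v,x_1,\dots,x_T$ be the faces given by (L2), with $T\le\ell n$, and set
$$
\sigma_i:=\sqrt{d(x_i,x_i+u)} .
$$
Since $\dist(x_T,v^*)\le\ell$, we have $N(x_T,x_T+u)\le1+2\ell\le2\Lambda$. By \eqref{eq:compare},
\begin{equation}\label{eq:end}
\sigma_T^2\le15\Lambda .
\end{equation}
Each $x_i$ is within distance $\ell$ of the path. Hence \eqref{eq:middle} gives $N(x_i,t)\ge m-K-1-\ell\ge m-401\Lambda$ for $t=p,q,\infty$, and so
\begin{equation}\label{eq:far}
d(x_i,t)\ge\tfrac16(m-402\Lambda)>66000\Lambda .
\end{equation}

We prove by induction that $|\sigma_i-\sigma_0|\le i/(\ell(n+1))$ for $0\le i\le T$. Suppose that this holds for some $i<T$. Then $\sigma_i\le\sigma_0+1$, so $\sigma_i^2\le2100\Lambda$ by \eqref{eq:start}. Since $30\cdot2100+10<66000$, inequality \eqref{eq:far} shows that the pair $(x_i,x_i+u)$ satisfies \eqref{eq:screen}. Lemma~\ref{lem:step}, applied with the vector $a\in\U$ for which $x_{i+1}=x_i-a$, gives the claim for $i+1$.

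We conclude that $|\sigma_T-\sigma_0|\le1$. However, \eqref{eq:start} and \eqref{eq:end} give $\sigma_0-\sigma_T\ge(\sqrt{66}-\sqrt{15})\sqrt\Lambda>4$. This is a contradiction.
\end{proof}

\subsection{Gaussian tails and the maximum}

We now return to the untilted dimer model. The constant $C$ is that of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:tails}
Let $X=h(p)-h(q)$. For all $\lambda\in\mathbb R$ and $t\ge0$,
$$
\E\exp\big(\lambda(X-\E X)\big)\le\exp\big(\tfrac12C\lambda^2\log n\big),\qquad
\Prob\big(|X-\E X|\ge t\big)\le2\exp\Big(-\frac{t^2}{2C\log n}\Big).
$$
For every $A>0$, with probability at least $1-2n^{-A}$,
$$
\max_x|h(x)-\E h(x)|\le\sqrt{2C(A+1)}\,\log n .
$$
\end{corollary}
\begin{proof}
The function $f(\lambda)=\log\E\exp(\lambda(X-\E X))$ satisfies $f(0)=f'(0)=0$, and $f''(\lambda)$ is the variance of $X$ under \eqref{eq:tilt}. Theorem~\ref{thm:main} gives the first inequality, and Markov's inequality the second. For the last claim, take $q=\infty$ and sum the tail bound over the $n$ faces $p\in D$.
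\end{proof}

By \eqref{eq:metric}, the theorem also bounds the expected number of double-dimer loops around any face by $2C\log n$.

\begin{remark}
The order $\log n$ of the variance is attained in the solvable examples \cite{johansson}. Neither simple connectivity nor periodicity can be dropped. The subgraph of $\Z^2$ formed by $r$ concentric square cycles encloses $\mathcal O(r^2)$ faces. Its central height is, up to a constant, a sum of $r$ independent fair bits, and has variance $r/4$. The same law arises on the full square when the weights of all the other edges tend to zero.
\end{remark}

\subsection{Decay of the spectrum of a cut}\label{sec:decay}

Consider a simple dual path from $q$ to $p$ that crosses the edges $e_1,\dots,e_k$ of $G$, always with the black endpoint on the same side. A straight cut of the hexagonal lattice is the basic example. Let $Y$ be the number of these edges that belong to $M$. Then $h(p)-h(q)$ equals $\pm Y$ plus a constant.

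Multiplying the weights of $e_1,\dots,e_k$ by $z$ is an update of rank at most $k$ of the Kasteleyn matrix. By Kenyon's theorem \cite{kenyon97}, the inverse Kasteleyn matrix yields a $k\times k$ \emph{correlation kernel} $Q$, whose principal minor on an index set $S$ is $\Prob(e_j\in M\text{ for all }j\in S)$. Thus
\begin{equation}\label{eq:kernel}
\E z^Y=\det\big(I+(z-1)Q\big),\qquad \Var Y=\operatorname{tr}(Q-Q^2).
\end{equation}
The relevant modes of the cut are the eigenvalues of $Q$ that stay away from $0$ and $1$. Their number obeys a bound of the same form as the ranks of the updates in \cite{mr}.

\begin{corollary}\label{cor:decay}
For all faces $p,q$ and every $\lambda\in\mathbb R$, the function $\E z^{h(p)-h(q)}$ has at most $13C\log n$ zeros with $\lambda\le\log|z|\le\lambda+1$. For a cut as above and $0<\varepsilon<1$, at most
$$
13C\log n\,\big\lceil2\log(1+1/\varepsilon)\big\rceil
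$$
eigenvalues $c$ of $Q$ satisfy $\min\{|c|,|1-c|\}\ge\varepsilon$. Zeros and eigenvalues are counted with multiplicity.
\end{corollary}
\begin{proof}
Tilting by $\lambda$ divides the zeros by $\exp(\lambda)$, so the zeros in question acquire a modulus $r\in[1,\exp(1)]$. We use the factorization from the proof of Lemma~\ref{lem:product}.

A real zero gives a factor $z+r$, which contributes $r/(1+r)^2>1/13$ to the tilted variance. A conjugate pair gives a factor $z^2+\alpha z+r^2$ with $0\le\alpha\le2r$. Its contribution is at least
$$
4\,\Prob(Y_j=0)\,\Prob(Y_j=2)\ge\frac{4r^2}{(1+r)^4}>\frac2{13}.
$$
The first claim now follows from Theorem~\ref{thm:main}.

By \eqref{eq:kernel}, an eigenvalue $c$ with $\min\{|c|,|1-c|\}\ge\varepsilon$ gives the zero $\rho=1-1/c$ of $\E z^Y$, and $\big|\log|\rho|\big|\le\log(1+1/\varepsilon)$. Covering this range by unit intervals gives the second claim.
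\end{proof}

\section{Conclusions}

We have shown that the height function of a periodic dimer model is sub-Gaussian with variance proxy $\mathcal O(\log n)$ on every simply connected region, uniformly in the boundary and in the weights. The argument uses no formula for the inverse Kasteleyn matrix and no regularity of a limit shape.

The theorem controls the distance between the surface and its mean. It does not estimate the distance between that mean and the solution of the variational problem, and it does not identify the limiting field. We have made no attempt to optimize the constant. A natural next step is to replace $\log n$ with $\log(2+\dist(p,q))$. Our proof follows a loop until it closes, so this would require a new argument for very long loops.

\end{document}
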